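\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{sat}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{korr}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\newtheorem{remark}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pk}[1]{\mathbb{P}\left\{#1\right\}}
\newcommand{\E}[1]{\mathbb{E}\left\{#1\right\}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\EQD}{\stackrel{d}{=}}
\newcommand{\todis}{\stackrel{d}{\rightarrow}}
\newcommand{\sk}[2]{\langle #1,#2\rangle}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
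\newcommand{\proofof}[2]{\medskip\noindent\textsc{Proof of #1} \ref{#2}.}
\newcommand{\QED}{\hfill$\Box$}

\begin{document}

\title{Gaussian maxima are mixtures of max-stable laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract:} In \cite{H}, max-stable distributions and generalised Pickands constants were expressed through the location of the maximum of a tilted process. By iterating a decomposition of this kind, we show that the maximum of any centred Gaussian vector with $N$ components is the product of a Fr\'echet random variable with index $2\ln N$ and an independent random variable, up to an error $O((\ln N)^{-1/3})$ in total variation. Nothing is assumed about the covariance matrix, and the index is optimal. Hence every limit law of Gaussian maxima on the finest possible scale is a randomly shifted Gumbel law. Applications include the sharp lower bound for the variance of Gaussian maxima, the form of the limit laws of log-correlated fields under covariance bounds alone, and random extremal indices and Pickands constants without mixing conditions.
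\end{quote}

\section{Introduction}

Let $G$ be a unit Gumbel random variable (rv), with distribution function (df) $\exp(-e^{-x})$. Both $G$ and the Fr\'echet rv's $e^{G/\alpha}$, $\alpha>0$, which have df $\exp(-x^{-\alpha})$, are max-stable. Throughout, $X=(X_1,\ldots,X_N)$, $N\ge2$, is a centred Gaussian vector with an arbitrary, possibly singular, covariance matrix, and
\[
M=\max_{1\le i\le N}X_i,\qquad L=2\ln N .
\]
We write $\NN$ for a standard normal rv and $\Psi(u)=\pk{\NN>u}$.

The basic example is that of independent standard normal components. If $N\Psi(b)=1$, then $b^2\sim L$ and $b(M-b)\todis G$ as $N\to\infty$, or equivalently
\begin{equation}\label{iid}
L\ln (M/b)\todis G .
\end{equation}
Thus $M/b$ is close to a Fr\'echet rv with index $L$. The same holds for stationary sequences whose correlations satisfy $r(n)\ln n\to0$, see \cite{Berman}.

Stronger dependence is known to act in two ways. High correlations at short range produce clusters, which are described by the max-stable processes of Brown--Resnick type \cite{BR,HR,KSH}. The limit df becomes $\exp(-\HH e^{-x})$, see \cite{Pickands,HHR}, where $\HH$ is a Pickands constant
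\begin{equation}\label{pick}
\HH_Z^\delta=\lim_{T\to\infty}\frac1{T^{d}}\,\E{\sup_{t\in\delta\Z^d\cap[0,T]^d}e^{Z(t)}},\qquad \delta\ge0 .
\end{equation}
Here $Z$ is the spectral process and $0\Z^d$ means $\R^d$. The {\it inf-argmax representation} of \cite[Th.\ 4.2]{H} splits a max-stable df according to the first index at which the maximum is attained, and treats each term by exponential tilting. In \cite[Th.\ 5.1]{H} it identifies the extremal index $\delta^d\HH_Z^\delta$, $\delta>0$, with the probability that a tilted process attains its maximum at the origin.

Correlations at long range make the constant random. The limit is then a {\it randomly shifted Gumbel law}, with df
\begin{equation}\label{rsg}
\E{\exp(-\Lambda e^{-x})},\qquad x\in\R,
\end{equation}
for some rv $\Lambda>0$. Such limits were found for stationary sequences with $r(n)\ln n\to\lambda>0$ in \cite{MY} and for branching Brownian motion in \cite{LS}. They were later established for branching random walks, the planar Gaussian free field and classes of log-correlated fields \cite{Aidekon,BDZ,BL,Madaule,DRZ}. For still slower decay of correlations the fluctuations are larger and can be normal, see \cite{MY,LM}.

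Each of these derivations of \eqref{rsg} uses a mixing, branching or Markov structure of the model to produce many pieces that are nearly independent after conditioning. This leaves open whether \eqref{rsg} is a property of the models or of Gaussian maxima as such. We show that no structure is needed. Our results are the following.

\begin{itemize}
\item[A)] For every $X$ there is a rv $V$, independent of $G$, such that
\[
\dtv\bigl(M,\;Ve^{G/L}\bigr)\le C L^{-1/3},
\]
with an absolute constant $C$, see Theorem \ref{main}. Here $\dtv$ is the total variation distance between the laws. Theorem \ref{poly} gives a version for vectors of maxima and for order statistics.

\item[B)] If $M$ is concentrated near $b>0$, then it cannot fluctuate on a scale finer than $b/L$, and every limit law on that scale has the form \eqref{rsg}, see Theorem \ref{types}. It follows that independent components asymptotically minimise $\Var(M)/(\E M)^2$. For log-correlated fields, the covariance bounds that give tightness already force all limit laws to be randomly shifted Gumbel laws.

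\item[C)] Along subsequences, every Gaussian array with unit variances has a {\it random extremal index}, which is determined by an inf-argmax formula. Consequently, the classical Gumbel limit holds as soon as it holds at one level. For stationary fields in continuous time the Pickands constant is replaced by a rv in the same way. See Theorems \ref{index} and \ref{cont}.
\end{itemize}

The closest results that hold for arbitrary covariances concern the size and the convexity of the law of $M$. Anti-concentration bounds, sharp up to constant factors, are given in \cite{Nazarov,CCK,DEZ}, and Ehrhard's inequality \cite{Ehrhard} shows that $M$ has the law of a convex function of $\NN$. We are not aware of an earlier result which finds a max-stable factor in $M$ without assumptions on the covariance.

The proof starts from the cones on which the argmax is constant. Integration by parts in the direction of the Gaussian barycentre of such a cone splits off an exponential rv, and leaves a mixture of Gaussian laws on the cone and its facets. Exponential tilting bounds the rate of this rv by $L$. The step can be repeated, with rates $2L,3L,\ldots$, and the resulting sum is R\'enyi's representation \cite{Renyi} of $G/L$. Integration by parts over the faces of a polytope has been used before to bound Gaussian surface areas and derivatives, see \cite{Nazarov,FK}. The bound for the barycentre is the level-one inequality \cite{Talagrand}, and the exponential rv is extracted as in Stein's method \cite{PR}.

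The paper is organised as follows. Section \ref{s2} states the factorisation. Section \ref{s3} deals with limit laws, and Section \ref{s4} with extremal indices and Pickands constants. Further consequences and open questions are in Section \ref{s5}. Section \ref{s6} contains the proofs, and the Appendix two auxiliary lemmas.

\section{The Fr\'echet factor of Gaussian maxima}\label{s2}

We normalise the total variation distance by $\dtv(U,U')=\sup_B|\pk{U\in B}-\pk{U'\in B}|$, and write $x_+=\max(x,0)$.

\begin{theo}\label{main}
There is an absolute constant $C$ such that, for every $N\ge2$ and every centred Gaussian vector $(X_1,\ldots,X_N)$, there exists a real rv $V$ independent of $G$ with
\begin{equation}\label{eqmain}
\dtv\bigl(M,\;Ve^{G/L}\bigr)\le CL^{-1/3}.
\end{equation}
In particular, with $\Lambda=(V_+)^L$,
\begin{equation}\label{df}
\sup_{x>0}\Bigl|\pk{M\le x}-\E{\exp(-\Lambda x^{-L})}\Bigr|\le CL^{-1/3}.
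\end{equation}
\end{theo}

The variances need not be equal. So the theorem also covers boundary crossing probabilities $\pk{X_i\le xt_i,\ i\le N}$ with arbitrary $t_i>0$.

Theorem \ref{main} is a special case of a result on piecewise linear maps. A {\it cone} will always mean an intersection of finitely many closed half-spaces of $\R^n$ whose boundaries contain the origin. Its {\it facets} are its faces of codimension one within its linear span.

\begin{de}
Let $N\ge2$ and $r\ge1$ be integers. A map $f:\R^n\to\R^d$ is {\it $(N,r)$-polyhedral} if $\R^n$ is the union of at most $N^r$ cones with non-empty, pairwise disjoint interiors, such that each cone has at most $rN$ facets and $f$ agrees with a linear map on its interior.
\end{de}

Below, $\Gamma_a$ denotes a gamma rv with density proportional to $x^{a-1}e^{-x}$. Note that $-\ln\Gamma_1\EQD G$.

\begin{theo}\label{poly}
Let $\xi$ be a standard Gaussian vector in $\R^n$, and let $f:\R^n\to\R^d$ be $(N,r)$-polyhedral. There is a random vector $V\in\R^d$, independent of $\Gamma_r$, such that
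\[
\dtv\bigl(f(\xi),\;\Gamma_r^{-1/L}\,V\bigr)\le C_{d,r}L^{-1/3},
\]
where $C_{d,r}$ depends only on $d$ and $r$.
\end{theo}

\begin{example}\label{ex1}
Write $X_i=\sk{a_i}{\xi}$. After repeated vectors $a_i$ are deleted, the maximum is linear on each of the cones
\begin{equation}\label{argmax}
\{x\in\R^n:\ \sk{a_i}{x}\ge\sk{a_j}{x}\text{ for all }j\},
\end{equation}
and those with non-empty interior show that it is $(N,1)$-polyhedral. Intersecting $d$ such families shows that a vector of $d$ maxima, each over $N$ jointly Gaussian rv's, is $(N,d)$-polyhedral. The vector of the $r$ largest components of $X$ is $(N,r)$-polyhedral, the cones being indexed by the locations of these components.
\end{example}

\begin{remark}
The index $L$ is optimal. Suppose that \eqref{eqmain} held with $e^{G/(cL)}$ for some $c<1$ and an error tending to $0$. Then \eqref{iid} would give $G\EQD G/c+W$ with $W$ independent of $G$, which is impossible by comparison of variances. In the same way, $\Gamma_r$ cannot be replaced by $\Gamma_a$ with $a<r$, because the $r$th largest of $N$ independent standard normal rv's satisfies \eqref{iid} with the limit $-\ln\Gamma_r$.
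\end{remark}

The next example shows that the factor need not come from independent peaks.

\begin{example}\label{ex2}
Let $X_{ij}=(\eta_i+\eta_j)/\sqrt2$, $1\le i<j\le n$, with independent standard normal $\eta_i$. The two largest components always have correlation $1/2$. If $n\Psi(b)=1$, then the Poisson limit for the largest $\eta_i$ gives
\[
L\ln\frac{M}{\sqrt2\,b}\todis-\ln\bigl(U\Gamma_2^2\bigr),
\]
where $U$ is uniform on $(0,1)$ and independent of $\Gamma_2$. Legendre's duplication formula says that $\Gamma_2^2\EQD4\Gamma_1\Gamma_{3/2}$ with independent factors. So the limit is indeed $G$ plus an independent rv.
\end{example}

\section{Limit laws of Gaussian maxima}\label{s3}

In this section and the next, $M_n$ is the maximum of a centred Gaussian vector with $N_n\to\infty$ components, and $L_n=2\ln N_n$. No relation between the vectors is assumed.

\begin{theo}\label{types}
Let $a_n,b_n>0$ satisfy $a_nb_n\to\infty$, and suppose that $a_n(M_n-b_n)\todis\Xi$ for a real rv $\Xi$. Set $c_n=a_nb_n/L_n$.

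i) The sequence $c_n$ is bounded. For each of its limit points $c$ there is a real rv $W$, independent of $G$, such that
\[
\Xi\EQD cG+W .
\]

ii) $\Xi\EQD\phi(\NN)$ for some convex function $\phi:\R\to\R$.

iii) Conversely, let $c\ge0$, let $\phi:\R\to\R$ be convex and let $\NN$ be independent of $G$. Then $cG+\phi(\NN)$ occurs as such a limit with $c_n\to c$.
\end{theo}

Statement ii) is a direct consequence of Ehrhard's inequality, and is included for comparison. Together with iii), it shows that the limits with $c=0$ are exactly the convex functions of a normal rv. On the finest scale $c>0$, the limit $\Xi/c$ has a df of the form \eqref{rsg}. The classical norming $a_n\sim b_n\sim\sqrt{L_n}$ corresponds to $c=1$.

\begin{korr}\label{var}
If $\E{M_n}>0$ for all $n$, then
\begin{equation}\label{eqvar}
\liminf_{n\to\infty}\frac{L_n^2\,\Var(M_n)}{(\E{M_n})^2}\ge\frac{\pi^2}{6}.
\end{equation}
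If the ratio converges to $\pi^2/6$, then $L_n(M_n/\E{M_n}-1)\todis G-\E G$.
\end{korr}

Equality holds in \eqref{eqvar} for independent standard normal components. For unit variances, the bound with a smaller constant follows from \cite{CCK,DEZ}.

We turn to log-correlated fields. Let $X_n(t)$, $t\in\{1,\ldots,n\}^d$, be centred Gaussian fields such that
\begin{equation}\label{log}
\sup_{n,s,t}\Bigl|\E{X_n(s)X_n(t)}-\ln\frac{n}{\max(|s-t|,1)}\Bigr|<\infty .
\end{equation}
By \cite[Th.\ 1.2]{DRZ}, their maxima $M_n$ are tight after subtraction of
\begin{equation}\label{mn}
m_n=\sqrt{2d}\,\ln n-\frac{3}{2\sqrt{2d}}\ln\ln n .
\end{equation}
Convergence to a randomly shifted Gumbel law is proved there under additional assumptions on the convergence of the covariances near and off the diagonal. Under \eqref{log} alone convergence can fail, as one sees by adding an independent normal rv to $X_n$ for even $n$. The form of the limits survives.

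\begin{korr}\label{logc}
Suppose that $M_n-m_n$ is tight for some constants $m_n\to\infty$ with $L_n/m_n\to\theta\in(0,\infty)$. Then every subsequential limit of $M_n-m_n$ has df
\[
\E{\exp(-\Lambda e^{-\theta x})},\qquad x\in\R,
\]
for some rv $\Lambda\in(0,\infty)$. In particular this holds under \eqref{log}, with $m_n$ from \eqref{mn} and $\theta=\sqrt{2d}$.
\end{korr}

\section{Random extremal indices and Pickands constants}\label{s4}

Suppose now that the components $X_{n,i}$, $i\le N_n$, have unit variances, and define levels by $N_n\Psi(u_n(\tau))=\tau$. The array has extremal index $\vartheta$ if
\begin{equation}\label{ei}
\lim_{n\to\infty}\pk{M_n\le u_n(\tau)}=e^{-\vartheta\tau}
\end{equation}
for all $\tau>0$. For stationary sequences, the exponential form of the limit is derived in \cite{Lead} from a mixing condition. Without stationarity or mixing, the following holds.

\begin{theo}\label{index}
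i) Every subsequence has a further subsequence along which
\begin{equation}\label{rei}
\pk{M_n\le u_n(\tau)}\to\E{e^{-\tau\Lambda}}\quad\text{for all }\tau>0,
\end{equation}
where $\Lambda\ge0$ is a rv with $\E\Lambda\le1$.

ii) Along any subsequence satisfying \eqref{rei}, for all $\tau>0$,
\begin{equation}\label{infarg}
\E{\Lambda e^{-\tau\Lambda}}=\lim_{n\to\infty}\frac1{N_n}\sum_{i=1}^{N_n}
\pk{\inf\operatorname{argmax}_{j\le N_n}X_{n,j}=i\ \Big|\ X_{n,i}=u_n(\tau)} .
\end{equation}

iii) If \eqref{ei} holds with the same $\vartheta$ for two distinct values of $\tau$, then it holds for all $\tau>0$. If $\vartheta=1$, one value of $\tau$ suffices.
\end{theo}

The conditional laws in \eqref{infarg} are those given by Gaussian regression. Formula \eqref{infarg} is a counterpart, for arbitrary arrays, of the argmax formula for $\HH_Z^\delta$ in \cite[Th.\ 5.1]{H}.

\begin{example}
For the arrays of \cite{HHR}, $\Lambda$ is a constant, namely the extremal index of the limiting Brown--Resnick sequence. For stationary sequences with $r(n)\ln n\to\lambda$, the result of \cite{MY} gives $\Lambda=\exp(\sqrt{2\lambda}\,\NN-\lambda)$.
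\end{example}

In continuous time, let $X(t)$, $t\in\R^d$, be a centred stationary Gaussian field with continuous paths and covariance function
\begin{equation}\label{pc}
r(t)=1-|t|^\alpha+o(|t|^\alpha),\qquad t\to0,
\end{equation}
where $\alpha\in(0,2]$. Let $\HH_\alpha$ be the constant \eqref{pick} for $\delta=0$ and $Z(t)=\sqrt2B_\alpha(t)-|t|^\alpha$, where $B_\alpha$ is a centred Gaussian field with $B_\alpha(0)=0$ and incremental variance $|s-t|^\alpha$. For large $T$, let $u_T(\tau)$ be the largest solution of $T^du^{2d/\alpha}\Psi(u)=\tau$.

\begin{theo}\label{cont}
Under \eqref{pc}, every sequence $T\to\infty$ has a subsequence along which
\[
\pk{\sup_{t\in[0,T]^d}X(t)\le u_T(\tau)}\to\E{e^{-\tau\Lambda}}\quad\text{for all }\tau>0,
\]
where $\Lambda\ge0$ is a rv with $\E\Lambda\le\HH_\alpha$. If the probability converges to $e^{-\tau\HH_\alpha}$ as $T\to\infty$ for one $\tau>0$, then it does so for all $\tau>0$.
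\end{theo}

Nothing is assumed here about $r$ away from the origin. The classical Gumbel limit is the case $\Lambda=\HH_\alpha$.

\section{Discussions \& Further Results}\label{s5}

\subsection{Freezing}
In branching and log-correlated models, the partition function at low temperature converges to a scale mixture of positive stable laws. This is part of the freezing phenomenon, see \cite{DS,SZ}. For sums of powers, the corresponding statement holds for every Gaussian vector.

\begin{sat}\label{freeze}
There is an absolute constant $C$ such that, for every $X$ and every $p>0$, there exists a rv $\Lambda\ge0$ with
\[
\sup_{s>0}\Bigl|\E{\exp\Bigl(-s\sum_{i=1}^N(X_i)_+^p\Bigr)}-\E{\exp(-\Lambda s^{L/p})}\Bigr|\le CL^{-1/3}.
\]
\end{sat}

For $p>L$, the second expectation is the Laplace transform of $\Lambda^{p/L}S$, where $S$ is positive $(L/p)$-stable and independent of $\Lambda$.

\subsection{Dilations of polyhedra}
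Let $\gamma_n$ be the standard Gaussian measure on $\R^n$ and let $P=\{x:\sk{a_i}{x}\le1,\ i\le N\}$. Then $\gamma_n(tP)=\pk{M\le t}$. By \eqref{df}, this is uniformly within $\varepsilon=CL^{-1/3}$ of a completely monotone function of $t^{-L}$, whatever the dimension. Jensen's inequality gives
\[
\gamma_n(tP)\le\bigl(\gamma_n(P)+\varepsilon\bigr)^{t^{-L}}+\varepsilon,\qquad t\ge1 .
\]
For cubes of fixed Gaussian measure and $t=1+O(1/L)$, this is asymptotically an equality.

\subsection{Open questions}
Our results give the form of the limit laws. They do not identify $\Lambda$ in a given model, nor do they prove convergence. For $c>0$ there is also a gap between parts i) and iii) of Theorem \ref{types}: we do not know whether $W$ always has the law of a convex function of $\NN$. Finally, we do not know the optimal exponent of $L$ in \eqref{eqmain}.

\section{Proofs}\label{s6}

For a cone $D\subset\R^n$, let $\gamma(D)>0$ be its standard Gaussian measure within its own linear span, with $\gamma(\{0\})=1$. Let $\xi_D$ be a standard Gaussian vector of that span, conditioned to lie in $D$. If $D'$ is a random cone with finitely many values, then $\xi_{D'}$ has the corresponding mixture law. Every facet of $D$ is a cone with at most as many facets as $D$. Below, $\EE,\EE_0,\EE_1,\ldots$ are unit exponential rv's, independent of each other and of everything else.

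The following lemma is the step that we iterate.

\begin{lem}\label{step}
Let $A:\R^n\to\R^d$ be linear, let $\theta>1$, and let $D$ be a cone with $\gamma(D)\ge e^{-\theta/2}$. There is a random cone $D'$, equal to $D$ or to one of its facets, such that
\begin{equation}\label{weights}
\pk{D'=F}\le\frac{\gamma(F)}{\sqrt\theta\,\gamma(D)}\quad\text{for each facet }F,
\end{equation}
and
\begin{equation}\label{onestep}
\dtv\bigl(A\xi_D,\;e^{\EE/\theta}A\xi_{D'}\bigr)\le\frac{2d+1}{\sqrt\theta}.
\end{equation}
\end{lem}

\proofof{Lemma}{step}
Let $v=\E{\xi_D}$, which belongs to $D$. By Jensen's inequality,
\[
e^{|v|^2}\le\E{e^{\sk v{\xi_D}}}\le\frac{e^{|v|^2/2}}{\gamma(D)} .
\]
The law of $\xi_D$ is a Gaussian law restricted to a convex set, so the Brascamp--Lieb inequality \cite{BrLi} bounds the variance of a linear functional of $\xi_D$ by its unrestricted value. Together these give
\begin{equation}\label{bary}
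|v|^2\le\theta,\qquad \Var\bigl(\sk v{\xi_D}\bigr)\le|v|^2 .
\end{equation}

For a facet $F$, let $n_F$ be its inner unit normal in the span of $D$, and put
\[
w_F=\frac{\sk v{n_F}\,\gamma(F)}{\sqrt{2\pi}\,\gamma(D)} .
\]
Since $v\in D$, we have $w_F\ge0$. Let $h:\R^d\to\R$ be a bounded $C^1$ function with bounded gradient. We apply the divergence theorem on $D$ to the vector field $h(Ax)e^{-|x|^2/2}v$. As each facet spans a hyperplane through the origin in the span of $D$, we obtain
\begin{equation}\label{ibp}
\E{\sk{Av}{\nabla h(A\xi_D)}}=\E{\sk v{\xi_D}\,h(A\xi_D)}-\sum_Fw_F\,\E{h(A\xi_F)} .
\end{equation}
The choice $h=1$ shows that $\sum_Fw_F=|v|^2\le\theta$. We may therefore define $D'$ by
\[
\pk{D'=F}=\frac{w_F}{\theta},\qquad\pk{D'=D}=1-\frac{|v|^2}{\theta}.
\]
Now \eqref{weights} follows from $\sk v{n_F}\le|v|\le\sqrt\theta$.

Write $Y=A\xi_D$ and $Y'=A\xi_{D'}$. By \eqref{bary}, replacing $\sk v{\xi_D}$ in \eqref{ibp} by its mean $|v|^2$ causes an error of at most $\sqrt\theta\,\|h\|_\infty$. The vector $Y$ is log-concave with mean $Av$. So by Lemma \ref{dil}, replacing $Av$ by $Y$ on the left-hand side of \eqref{ibp} causes an error of at most $4d\|h\|_\infty$. Moreover,
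\[
|v|^2\,\E{h(Y)}-\sum_Fw_F\,\E{h(A\xi_F)}=\theta\bigl(\E{h(Y)}-\E{h(Y')}\bigr).
\]
After division by $\theta$ we arrive at
\begin{equation}\label{stein}
\Bigl|\E{h(Y)-\theta^{-1}\sk Y{\nabla h(Y)}}-\E{h(Y')}\Bigr|\le\frac{\sqrt\theta+4d}{\theta}\,\|h\|_\infty .
\end{equation}

Let $g$ be a compactly supported $C^1$ function with $|g|\le1$, and take
\[
h(y)=\E{g(e^{\EE/\theta}y)}=\int_0^\infty\theta e^{-\theta t}g(e^ty)\,dt .
\]
Then $|h|\le1$, and $h$ is $C^1$ with bounded gradient because $\theta>1$. Integration by parts in $t$ gives $\sk y{\nabla h(y)}=\theta(h(y)-g(y))$. Hence \eqref{stein} reads
\[
\Bigl|\E{g(Y)}-\E{g(e^{\EE/\theta}Y')}\Bigr|\le\frac{\sqrt\theta+4d}{\theta}.
\]
The supremum of the left-hand side over all such $g$ is twice the total variation distance, and \eqref{onestep} follows.
\QED

\proofof{Theorem}{poly}
Note that $L>1$. Set
\[
a=r+L^{-1/2},\qquad k=\lceil L^{1/3}\rceil,\qquad\theta_j=(a+j)L,\quad 0\le j\le k,
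\]
and define
\[
\Pi_j=\prod_{i=j}^{k-1}e^{\EE_i/\theta_i},\qquad
\varepsilon_j=\sum_{i=j}^{k-1}\frac{2d+1+r}{\sqrt{\theta_i}},
\]
so that $\Pi_k=1$ and $\varepsilon_k=0$. Call a cone {\it $j$-good} if it has at most $rN$ facets and
\[
\gamma(D)\ge e^{-\theta_j/2}=N^{-(a+j)} .
\]
We claim that, for every $j$-good cone $D$ and every linear $A:\R^n\to\R^d$, there is a random vector $V$ independent of $\Pi_j$ with
\begin{equation}\label{claim}
\dtv(A\xi_D,\Pi_jV)\le\varepsilon_j .
\end{equation}

For $j=k$ take $V=A\xi_D$. Suppose that the claim holds for $j+1$, and apply Lemma \ref{step} to a $j$-good cone $D$ with $\theta=\theta_j$. The cone $D$ is itself $(j+1)$-good. A facet $F$ which is not $(j+1)$-good satisfies $\gamma(F)<\gamma(D)/N$. Thus, by \eqref{weights},
\[
\pk{D'\text{ is not }(j+1)\text{-good}}\le rN\cdot\frac{1}{N\sqrt{\theta_j}}=\frac r{\sqrt{\theta_j}} .
\]
For each $(j+1)$-good value of $D'$, take the vector provided by the induction hypothesis. For the other values take the zero vector. Let $V$ be the mixture of these vectors over the law of $D'$. Then
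\[
\dtv(A\xi_{D'},\Pi_{j+1}V)\le\varepsilon_{j+1}+\frac r{\sqrt{\theta_j}} .
\]
Multiplication of both vectors by the independent factor $e^{\EE_j/\theta_j}$ does not increase their distance. Combining this with \eqref{onestep} proves \eqref{claim}.

The law of $f(\xi)$ is a mixture of the laws of $A_D\xi_D$ with weights $\gamma(D)$. Here $D$ runs through the cones in the definition of $f$, and $A_D$ is the linear map which agrees with $f$ inside $D$. The cones that are not $0$-good have total weight at most $N^{r-a}=e^{-\sqrt L/2}$. Mixing once more, we obtain a vector $V'$ independent of $\Pi_0$ with
\begin{equation}\label{mix}
\dtv(f(\xi),\Pi_0V')\le e^{-\sqrt L/2}+\varepsilon_0\le e^{-\sqrt L/2}+2(2d+1+r)\sqrt{k/L}.
\end{equation}

Finally, $\Pi_0=B^{-1/L}$, where $B=\prod_{j=0}^{k-1}e^{-\EE_j/(a+j)}$. By Lemma \ref{beta},
\[
\dtv(kB,\Gamma_r)\le C_r\bigl(k^{-1}+L^{-1/2}\bigr).
\]
Since $\Pi_0V'=(kB)^{-1/L}V$ with $V=k^{1/L}V'$, the theorem follows from \eqref{mix} and the choice of $k$.
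\QED

\proofof{Theorem}{main}
By Example \ref{ex1}, Theorem \ref{poly} applies with $d=r=1$, and $\Gamma_1^{-1/L}\EQD e^{G/L}$. For $x>0$ we have $\pk{Ve^{G/L}\le x\mid V}=\exp(-(V_+/x)^L)$, which gives \eqref{df}.
\QED

\proofof{Theorem}{types}
i) Since $a_nb_n\to\infty$, we have $M_n/b_n\to1$ in probability. Hence $\pk{M_n>0}\to1$ and $a_nb_n\ln(M_n/b_n)\todis\Xi$. Let $V_n$ be given by Theorem \ref{main}. Then $\pk{V_n>0}\to1$, so after a change on an event of vanishing probability we may assume $V_n>0$. With $W_n=a_nb_n\ln(V_n/b_n)$ we obtain
\[
c_nG+W_n\todis\Xi,
\]
where $W_n$ is independent of $G$. The density of $G$ is at most $1$, so $\pk{|c_nG+W_n|\le K}\le2K/c_n$ for all $K>0$. Tightness forces $c_n$ to be bounded, and then $W_n$ is tight. It remains to pass to a subsequence along which $c_n\to c$ and $W_n$ converges in distribution.

ii) Let $\Phi=1-\Psi$. Ehrhard's inequality \cite{Ehrhard} states that $\Phi^{-1}\circ\gamma_n$ is concave under Minkowski combinations of convex sets. Thus $x\mapsto\Phi^{-1}(\pk{M_n\le x})$ is concave. If $Q_n$ is the quantile function of $a_n(M_n-b_n)$, it follows that $Q_n\circ\Phi$ is convex. The $Q_n$ converge to the quantile function $Q$ of $\Xi$ at its continuity points. Hence $\phi=Q\circ\Phi$ is convex, and $\Xi\EQD\phi(\NN)$.

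iii) First let $\phi(z)=\max_{j\le J}(\alpha_jz+\beta_j)$. Let $\NN,\eta_1,\ldots,\eta_n$ be independent standard normal rv's. For $n\ge3$ define $b_n$ by $n\Psi(b_n)=1$, and put $a_n=\max(cb_n,1)$ and
\[
X_{ij}=\Bigl(1+\frac{\beta_j}{a_nb_n}\Bigr)\eta_i+\frac{\alpha_j}{a_n}\NN,\qquad i\le n,\ j\le J .
\]
Then $N_n=nJ$ and $c_n\to c$. With $G_n=b_n(\max_i\eta_i-b_n)\todis G$, we have for large $n$
\[
a_n(M_n-b_n)=\max_{j\le J}\Bigl(\frac{a_n}{b_n}G_n+\frac{\beta_j}{b_n^2}G_n+\alpha_j\NN+\beta_j\Bigr)\todis cG+\phi(\NN).
\]
A general convex $\phi$ is an increasing limit of such functions, and a diagonal argument completes the proof.
\QED

\proofof{Corollary}{var}
Put $b_n=\E{M_n}$ and $a_n=L_n/b_n$, so that $c_n=1$. Consider a subsequence along which $\Var(a_nM_n)$ converges to a finite number $\sigma^2$. Along a further subsequence, $a_n(M_n-b_n)\todis\Xi$. Uniform integrability gives $\E\Xi=0$, and Fatou's lemma gives $\Var(\Xi)\le\sigma^2$. By Theorem \ref{types} i), $\Xi\EQD G+W$ with independent terms. Hence
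\[
\sigma^2\ge\Var(G)+\Var(W)=\pi^2/6+\Var(W).
\]
This proves \eqref{eqvar}. If $\sigma^2=\pi^2/6$, then $W$ is constant, and it equals $-\E G$.
\QED

\proofof{Corollary}{logc}
Apply Theorem \ref{types} i) with $a_n=1$ and $b_n=m_n$. Then $c=1/\theta$, and we take $\Lambda=e^{\theta W}$. Under \eqref{log} we have $L_n=2d\ln n$, so $L_n/m_n\to\sqrt{2d}$.
\QED

\proofof{Theorem}{index}
i) We have $u_n(\tau)^2\sim L_n$, and the derivative of $\ln\Psi(u)$ with respect to $\ln u$ is $-u^2(1+o(1))$ as $u\to\infty$. Therefore
\begin{equation}\label{levels}
\tau_n:=\bigl(u_n(1)/u_n(\tau)\bigr)^{L_n}\to\tau .
\end{equation}
By \eqref{df}, there are rv's $\Lambda_n\ge0$, not depending on $\tau$, such that
\[
\pk{M_n\le u_n(\tau)}=\E{e^{-\tau_n\Lambda_n}}+o(1).
\]
Choose a subsequence along which $\Lambda_n$ converges in distribution in $[0,\infty]$ to some $\Lambda$. Then \eqref{rei} holds. The union bound gives $\E{1-e^{-\tau\Lambda}}\le\tau$. Dividing by $\tau$ and letting $\tau\downarrow0$, we get $\E\Lambda\le1$ by monotone convergence.

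ii) Let $q_n(x)$ be the average in \eqref{infarg} with $u_n(\tau)$ replaced by $x$, and let $r_{ij}$ be the correlations of the $n$th vector. The $i$th term of the average is the probability that
\[
X_{n,j}-r_{ij}X_{n,i}\le(1-r_{ij})x\quad\text{for all }j,
\]
with strict inequality for $j<i$. Hence $q_n$ is non-decreasing. Splitting according to the first index at which the maximum is attained, and substituting $s=N_n\Psi(x)$, we find
\[
\pk{M_n>u_n(\tau)}=\int_0^\tau q_n(u_n(s))\,ds .
\]
The integrands are monotone in $s$, and the integrals converge to the differentiable function $1-\E{e^{-\tau\Lambda}}$. So the integrands converge to its derivative, which is \eqref{infarg}.

iii) Let $\Lambda$ correspond to any subsequence as in i). The function $\tau\mapsto(\E{e^{-\tau\Lambda}})^{1/\tau}$ is strictly increasing unless $\Lambda$ is constant. So \eqref{ei} for two values of $\tau$ forces $\Lambda=\vartheta$ almost surely. If \eqref{ei} holds with $\vartheta=1$ for one $\tau$, then
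\[
e^{-\tau}=\E{e^{-\tau\Lambda}}\ge e^{-\tau\E\Lambda}\ge e^{-\tau},
\]
and equality in Jensen's inequality gives $\Lambda=1$ almost surely. In both cases all subsequential limits agree, so the full sequence converges.
\QED

\proofof{Theorem}{cont}
Divide $[0,T]^d$ into $N$ equal cubes with side $\delta\sim(\ln T)^{-4/\alpha}$. Then $L\sim2d\ln T\sim u_T(\tau)^2$, and \eqref{levels} holds for the levels $u_T$. Let $M_T$ be the maximum of $X$ over the centres of the cubes. As in the proof of Theorem \ref{index} i), along a subsequence
\[
\pk{M_T\le u_T(\tau)}\to\E{e^{-\tau\Lambda}}\quad\text{for all }\tau>0,
\]
for some $\Lambda$ with values in $[0,\infty]$.

By \eqref{pc} and Dudley's entropy bound, the oscillation of $X$ on one cube has expectation $O(\delta^{\alpha/2})$. The increments within a cube have variance $O(\delta^\alpha)$. The Borell--TIS inequality and a union bound therefore give, for some constant $C$ and with probability tending to one,
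\[
0\le\sup_{t\in[0,T]^d}X(t)-M_T\le C\delta^{\alpha/2}\sqrt{\ln T}=o\bigl((\ln T)^{-1/2}\bigr).
\]
For $\tau'>\tau$, the difference $u_T(\tau)-u_T(\tau')$ is of exact order $(\ln T)^{-1/2}$. Since $\E{e^{-\tau\Lambda}}$ is continuous in $\tau>0$, the supremum has the same limit probabilities as $M_T$.

Fix $\epsilon>0$ so small that $r(t)<1$ for $0<|t|\le\epsilon\sqrt d$. Pickands' theorem, see \cite{Pickands} and \cite[Th.\ 7.1]{Pit}, states that
\[
\pk{\sup_{t\in[0,\epsilon]^d}X(t)>u}\sim\epsilon^d\HH_\alpha u^{2d/\alpha}\Psi(u),\qquad u\to\infty .
\]
Covering $[0,T]^d$ by $\lceil T/\epsilon\rceil^d$ such cubes gives $\E{1-e^{-\tau\Lambda}}\le\tau\HH_\alpha$, and hence $\E\Lambda\le\HH_\alpha$. The last assertion follows from Jensen's inequality, as in the proof of Theorem \ref{index} iii).
\QED

\proofof{Proposition}{freeze}
Write $\Sigma=\sum_i(X_i)_+^p$, and let $G_1,\ldots,G_N$ be independent copies of $G$, independent of $X$. Conditioning on $X$ gives
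\[
\pk{\max_iX_ie^{G_i/p}\le s^{-1/p}}=\E{e^{-s\Sigma}} .
\]
Let $G_i'$ be $G_i$ rounded up to a multiple of $\epsilon=L^{-1/3}$. If each $G_i$ is replaced by $G_i'$, the probability lies between $\E{e^{-se^\epsilon\Sigma}}$ and $\E{e^{-s\Sigma}}$, so it changes by at most $\epsilon$. Given $G_1',\ldots,G_N'$, the vector $(X_ie^{G_i'/p})_{i\le N}$ is centred Gaussian. Apply \eqref{df} to it with $x=s^{-1/p}$, and average over the countably many values of $(G_1',\ldots,G_N')$.
\QED

\section{Appendix}

We use the following inequality of Fradelizi \cite{Frad}: a log-concave probability density $p$ on $\R^m$ with mean $y_0$ satisfies $\sup p\le e^mp(y_0)$.

\begin{lem}\label{dil}
Let $Y$ be a log-concave random vector in $\R^d$ with mean $y_0$. For every bounded $C^1$ function $h$ with bounded gradient,
\[
\bigl|\E{\sk{Y-y_0}{\nabla h(Y)}}\bigr|\le4d\,\|h\|_\infty .
\]
\end{lem}

\proofof{Lemma}{dil}
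The claim is trivial if $Y$ is constant. Otherwise $Y$ has a log-concave density $p$ on the affine hull of its support, which has dimension $m\le d$. For $t\in(0,1)$, the vector $Y_t=y_0+t(Y-y_0)$ has density $p_t(y)=t^{-m}p(z)$, where $y=tz+(1-t)y_0$. Log-concavity gives $p(y)\ge p(z)^tp(y_0)^{1-t}$, and therefore
\[
p(z)\le p(y)\Bigl(\frac{\sup p}{p(y_0)}\Bigr)^{1-t}\le e^{d(1-t)}p(y).
\]
Thus $p_t\le\kappa_tp$ with $\kappa_t=t^{-d}e^{d(1-t)}$. It follows that
\[
|\E{h(Y)}-\E{h(Y_t)}|\le2\|h\|_\infty\int(p_t-p)_+\le2(\kappa_t-1)\|h\|_\infty .
\]
Divide by $1-t$ and let $t\uparrow1$. Since $(\kappa_t-1)/(1-t)\to2d$, the claim follows by dominated convergence.
\QED

\begin{lem}\label{beta}
Let $r,k\ge1$ be integers, $a\in[r,r+1]$ and $B=\prod_{j=0}^{k-1}e^{-\EE_j/(a+j)}$. Then
\[
\dtv(kB,\Gamma_r)\le C_r\bigl(k^{-1}+a-r\bigr).
\]
\end{lem}

\proofof{Lemma}{beta}
For $z\ge0$ we have $\E{B^z}=\prod_{j=0}^{k-1}(a+j)/(a+j+z)$. So $B$ has the beta law with parameters $a$ and $k$. The ratio of the density of $kB$ to that of $\Gamma_a$ vanishes for $x>k$. For $0<x<k$ it equals
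\[
\frac{\Gamma(a+k)}{\Gamma(k)k^a}\Bigl(1-\frac xk\Bigr)^{k-1}e^x\le\Bigl(1+\frac{C_r}k\Bigr)e^{x/k}\le\Bigl(1+\frac{C_r}k\Bigr)\Bigl(1+\frac{2x}k\Bigr).
\]
Integrating the excess of this ratio over $1$ against the law of $\Gamma_a$ gives $\dtv(kB,\Gamma_a)=O(1/k)$. The derivative of the gamma density with respect to $a$ has $L^1$ norm $\E{|\ln\Gamma_a-\E{\ln\Gamma_a}|}$, which is bounded for $a\in[r,r+1]$. Hence $\dtv(\Gamma_a,\Gamma_r)=O(a-r)$, and the proof is complete.
\QED

\begin{thebibliography}{99}

\bibitem{Aidekon} E. A\"id\'ekon, Convergence in law of the minimum of a branching random walk, {\it Ann. Probab.} 41 (2013), 1362--1426.

\bibitem{Berman} S. M. Berman, Limit theorems for the maximum term in stationary sequences, {\it Ann. Math. Statist.} 35 (1964), 502--516.

\bibitem{BL} M. Biskup and O. Louidor, Extreme local extrema of two-dimensional discrete Gaussian free field, {\it Comm. Math. Phys.} 345 (2016), 271--304.

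\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni, Convergence in law of the maximum of the two-dimensional discrete Gaussian free field, {\it Comm. Pure Appl. Math.} 69 (2016), 62--123.

\bibitem{BrLi} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, {\it J. Funct. Anal.} 22 (1976), 366--389.

\bibitem{BR} B. M. Brown and S. I. Resnick, Extreme values of independent stochastic processes, {\it J. Appl. Probab.} 14 (1977), 732--739.

\bibitem{CCK} V. Chernozhukov, D. Chetverikov and K. Kato, Comparison and anti-concentration bounds for maxima of Gaussian random vectors, {\it Probab. Theory Related Fields} 162 (2015), 47--70.

\bibitem{DS} B. Derrida and H. Spohn, Polymers on disordered trees, spin glasses, and traveling waves, {\it J. Stat. Phys.} 51 (1988), 817--840.

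\bibitem{DEZ} J. Ding, R. Eldan and A. Zhai, On multiple peaks and moderate deviations for the supremum of a Gaussian field, {\it Ann. Probab.} 43 (2015), 3468--3493.

\bibitem{DRZ} J. Ding, R. Roy and O. Zeitouni, Convergence of the centered maximum of log-correlated Gaussian fields, {\it Ann. Probab.} 45 (2017), 3886--3928.

\bibitem{Ehrhard} A. Ehrhard, Sym\'etrisation dans l'espace de Gauss, {\it Math. Scand.} 53 (1983), 281--301.

\bibitem{FK} X. Fang and Y. Koike, High-dimensional central limit theorems by Stein's method, {\it Ann. Appl. Probab.} 31 (2021), 1660--1686.

\bibitem{Frad} M. Fradelizi, Sections of convex bodies through their centroid, {\it Arch. Math.} 69 (1997), 515--522.

\bibitem{H} E. Hashorva, Representations of max-stable processes via exponential tilting, {\it Stochastic Process. Appl.} 128 (2018), 2952--2978. Theorem numbers refer to the arXiv version.

\bibitem{HHR} T. Hsing, J. H\"usler and R.-D. Reiss, The extremes of a triangular array of normal random variables, {\it Ann. Appl. Probab.} 6 (1996), 671--686.

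\bibitem{HR} J. H\"usler and R.-D. Reiss, Maxima of normal random vectors: between independence and complete dependence, {\it Statist. Probab. Lett.} 7 (1989), 283--286.

\bibitem{KSH} Z. Kabluchko, M. Schlather and L. de Haan, Stationary max-stable fields associated to negative definite functions, {\it Ann. Probab.} 37 (2009), 2042--2065.

\bibitem{LS} S. P. Lalley and T. Sellke, A conditional limit theorem for the frontier of a branching Brownian motion, {\it Ann. Probab.} 15 (1987), 1052--1061.

\bibitem{Lead} M. R. Leadbetter, Extremes and local dependence in stationary sequences, {\it Z. Wahrsch. Verw. Gebiete} 65 (1983), 291--306.

\bibitem{LM} J. Li and S. Muirhead, The maximum of a strongly correlated Gaussian process, arXiv:2605.20700 (2026).

\bibitem{Madaule} T. Madaule, Maximum of a log-correlated Gaussian field, {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} 51 (2015), 1369--1431.

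\bibitem{MY} Y. Mittal and D. Ylvisaker, Limit distributions for the maxima of stationary Gaussian processes, {\it Stochastic Process. Appl.} 3 (1975), 1--18.

\bibitem{Nazarov} F. Nazarov, On the maximal perimeter of a convex set in $\R^n$ with respect to a Gaussian measure, in {\it Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1807, Springer, 2003, 169--187.

\bibitem{PR} E. A. Pek\"oz and A. R\"ollin, New rates for exponential approximation and the theorems of R\'enyi and Yaglom, {\it Ann. Probab.} 39 (2011), 587--608.

\bibitem{Pickands} J. Pickands III, Upcrossing probabilities for stationary Gaussian processes, {\it Trans. Amer. Math. Soc.} 145 (1969), 51--73.

\bibitem{Pit} V. I. Piterbarg, {\it Asymptotic Methods in the Theory of Gaussian Processes and Fields}, American Mathematical Society, 1996.

\bibitem{Renyi} A. R\'enyi, On the theory of order statistics, {\it Acta Math. Acad. Sci. Hungar.} 4 (1953), 191--231.

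\bibitem{SZ} E. Subag and O. Zeitouni, Freezing and decorated Poisson point processes, {\it Comm. Math. Phys.} 337 (2015), 55--92.

\bibitem{Talagrand} M. Talagrand, How much are increasing sets positively correlated?, {\it Combinatorica} 16 (1996), 243--258.

\end{thebibliography}

\end{document}
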